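\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\title{The first moment of symmetric fourth power $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We insert the symmetric fourth power $L$-function into the Kuznetsov trace
formula and show that the geometric side is self-dual under Poisson summation,
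away from the places $2$ and $\infty$. We deduce an asymptotic formula, with
square-root error term, for the first moment of $L(\frac12,\Sym^4f)$ over
Hecke--Maass cusp forms of level $1$. The formula has an unexpected secondary
term, and it implies that infinitely many of these central values are non-zero.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we take up, for the symmetric fourth power, a problem that Booker
and Lee \cite{BL} treated for the symmetric square: to evaluate a spectral sum
of $L$-functions by summing a trace formula over Hecke operators. For the
square, identities of this kind go back to Zagier \cite{Za}, and the first
moment is now known very precisely (see \cite{BF} and its references).

Higher powers are much harder. An average of the Hecke eigenvalues
$\lambda(n^k)$ over $n\le X$ leads to Kloosterman sums with moduli near
$X^{k/2}$. Sarnak \cite{Sa}, commenting on Langlands' ``beyond endoscopy''
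proposal, pointed out that for $k\ge3$ Poisson summation in $n$ no longer
disposes of them. For $k=3$, Hoffstein, Jung and Lee \cite{HJL} used the cubic
theta function instead, and proved that infinitely many central values over
$\Q(\sqrt{-3})$ are non-zero. For $k=4$, moments have been computed at the edge
of the critical strip \cite{CM}, but we know of no earlier asymptotic formula
at the central point.

We show that for $k=4$ Poisson summation reproduces the sum that it is applied
to. This has the following consequences:
\begin{itemize}
\item We obtain an exact reciprocity formula for the geometric side of the
trace formula, in which every odd Euler factor is self-dual.
\item We evaluate the first moment of the central values over the $\asymp T^2$
Maass forms with spectral parameter of size $T$, with error
$O(T^{1+\varepsilon})$. The formula remains asymptotic in windows of length
$T^{3/5+\varepsilon}$.
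\item We find a secondary term of size $T^{3/2}\log T$, which the standard
recipe for moments \cite{CFKRS} does not produce.
\item We prove that each such window contains forms with non-zero central value.
\end{itemize}

Our averages carry the harmonic weight $1/L(1,\Sym^2f)$; unlike \cite{BL}, we
do not reach the arithmetic normalization. We use the automorphy of the
symmetric fourth power \cite{Kim} and do not reprove it. Nor do we make progress
on the Selberg eigenvalue conjecture, the other theme of \cite{BL}. It enters
here as an input, since our error term rests on its verification for
$\Gamma(128)$ by Booker, Lee and Str\"ombergsson \cite{BLS}.

\subsection{Notation and statement of main results}
Let $f_1,f_2,\ldots$ be the Hecke--Maass cusp forms for $\SL_2(\Z)$, of both
parities. Write $\frac14+r_j^2$, with $r_j>0$, for the Laplace eigenvalue of
$f_j$, and $\lambda_j(n)$ for its Hecke eigenvalues. If
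$\lambda_j(p)=\alpha_p+\alpha_p^{-1}$ then
$$
L(s,\Sym^4f_j)=\prod_p\prod_{k=-2}^2\bigl(1-\alpha_p^{2k}p^{-s}\bigr)^{-1}.
$$
By \cite[Thm.~B]{Kim} and \cite[Thm.~3.3.7]{KS}, this is the $L$-function of an
everywhere unramified cuspidal representation of $\GL_5$. Hence its product with
$$
L_\infty(s,r_j)=\prod_{k=-2}^2\Gamma_\R(s+2ikr_j),
\qquad\Gamma_\R(s)=\pi^{-s/2}\Gamma(\tfrac s2),
$$
is entire and invariant under $s\mapsto1-s$.

Let $\chi_4$ be the non-trivial character modulo $4$, and put
$$
Z_1(s)=\frac{1-2^{-3s/2}-2^{-2s}+2^{1-3s}}{1-2^{-1-s/2}}\cdot
\frac{\zeta(\frac{3s}2)}{\zeta(1+\frac s2)},\qquad
Z_4(s)=\frac{L(\frac{3s}2,\chi_4)}{L(1+\frac s2,\chi_4)},
$$
$$
B(s)=\tfrac12(2\pi)^{s/2}\Gamma(\tfrac s2)\zeta(s)
\bigl[\cos(\tfrac{\pi s}4)Z_1(s)+\sin(\tfrac{\pi s}4)Z_4(s)\bigr].
$$
With $c_0=2\gamma+\log\frac2{\pi^2}+\frac{\Gamma_\R'}{\Gamma_\R}(\frac12)$,
where $\gamma$ is Euler's constant, define
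$$
P_1(x)=\zeta(\tfrac32)(2x+c_0)+3\zeta'(\tfrac32),\qquad
P_2(x)=B(\tfrac12)(x+c_0)+B'(\tfrac12).
$$

\begin{theorem}\label{thm:main1}
Let $T\ge2$ and $T^{1/2}\le H\le T$. Let $W$ be a smooth function supported in
$[T,T+H]$ with $W^{(k)}\ll_kH^{-k}$ for all $k\ge0$. Then, for any
$\varepsilon>0$,
$$
\sum_{j=1}^\infty\frac{L(\frac12,\Sym^4f_j)}{L(1,\Sym^2f_j)}W(r_j)
=\frac1{\pi^2}\int W(r)\bigl[rP_1(\log r)+\sqrt r\,P_2(\log r)\bigr]\,dr
+O_\varepsilon\bigl(T^{1+\varepsilon}(T/H)^{3/2}\bigr).
$$
The leading coefficient $B(\frac12)$ of $P_2$ is positive.
\end{theorem}

\begin{remarks}\hspace{1pt}
\begin{enumerate}
\item
The recipe of \cite{CFKRS} gives only the term with $P_1$. The term with $P_2$
may be compared with the term $X^{3/4}$ in the cubic moment of quadratic
Dirichlet $L$-functions \cite{DW}.
\item
The reciprocity formula is Proposition~\ref{prop:rec}. The pattern of the
argument (trace formula, summation formula, trace formula in reverse) is that
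of the spectral reciprocity laws of Kuznetsov, Motohashi and Blomer--Li--Miller;
see \cite{BLM}. Moving the oscillation of the Bessel function into the complete
sum is a device from \cite{CI} and \cite{ILS}. The new ingredient is
Lemma~\ref{lem:odd}.
\item
There is a heuristic reason to expect such a symmetry, which plays no part in
the proof. The product $\zeta(s)L(s,\Sym^4f)$ is the symmetric square
$L$-function of a form on $\GL_3$, so it has an integral representation
involving a metaplectic theta function \cite{PPS}. Formally, its first moment
is the integral of one Eisenstein series against three theta functions, and the
latter may be permuted.
\end{enumerate}
\end{remarks}

\begin{theorem}\label{thm:main2}
Let $\varepsilon>0$, let $T$ be sufficiently large in terms of $\varepsilon$,
and suppose that $T^{3/5+\varepsilon}\le H\le T$. Then
$L(\frac12,\Sym^4f_j)>0$ for at least $HT^{-\varepsilon}$ indices $j$ with
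$r_j\in[T,T+H]$.
\end{theorem}

Finally, the moment may be recast as a Dirichlet series over the spectrum.
\begin{theorem}\label{thm:main3}
The series
$$
\sum_{j=1}^\infty\frac{L(\frac12,\Sym^4f_j)}{L(1,\Sym^2f_j)}\,r_j^{-w},
\qquad\Re(w)>3,
$$
continues meromorphically to $\Re(w)>1$. Its only singularities there are
double poles at $w=2$ and $w=\frac32$.
\end{theorem}

Throughout, $e(x)=e^{2\pi ix}$, $\sigma=\Re(s)$, $S(m,n;c)$ is the classical
Kloosterman sum and $v_p$ is the $p$-adic valuation. A quantity is
\emph{negligible} if it is $O_A(T^{-A})$ for every $A$.

\subsection{Outline of the paper}
Section~\ref{sec:tf} writes the moment, for $\sigma>2$, as a sum over
$\Q^\times$ of a product of local functions. Section~\ref{sec:rec} computes
their Fourier transforms and derives the reciprocity formula.
Section~\ref{sec:spec} chooses the test function and estimates the dual sum for
$\sigma>1$. The three theorems are deduced in Section~\ref{sec:proofs}.

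\section{The Kuznetsov trace formula}\label{sec:tf}
Define a multiplicative function by
$$
\nu_s(n)=\sum_{a^2b^2d^3=n}\frac{\mu^2(d)}{(ab^2d^3)^s}.
$$
With $X=p^{-s}$, its values at prime powers are
\begin{equation}\label{eqn:nu}
\nu_s(p^{2i})=X^i\,\frac{1-X^{i+1}}{1-X},\qquad
\nu_s(p^{2i+1})=X^{i+2}\,\frac{1-X^i}{1-X}\qquad(i\ge0).
\end{equation}
Put $L_r(s)=\prod_{k=-2}^2\zeta(s+2ikr)$. This is the symmetric fourth power
$L$-function of the Eisenstein series with Hecke eigenvalues
$\tau_r(n)=\sum_{ad=n}(a/d)^{ir}$.

\begin{lemma}\label{lem:series}
Let $\sigma>1$.
\begin{enumerate}
\item If $\lambda(n)$ are the Hecke eigenvalues of a Maass cusp form of weight
$0$ or $1$, level $N$, any character and real spectral parameter $r$, then
$$
\sum_{(n,N)=1}|\nu_s(n)\lambda(n^2)|\ll_{N,\sigma,\varepsilon}(1+|r|)^\varepsilon.
$$
\item We have
$L(s,\Sym^4f_j)=\zeta(2s)\zeta(3s)\sum_n\nu_s(n)\lambda_j(n^2)$, and likewise
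for $L_r(s)$ with $\tau_r$ in place of $\lambda_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Kim--Sarnak bound $|\lambda(p^k)|\le(k+1)p^{7k/64}$ \cite[App.~2]{Kim},
the Euler factor at $p$ of the sum in (1) is at most
$1+|\lambda(p^4)|p^{-\sigma}+O(p^{-9/8})$. Let $\Pi$ be the symmetric fourth
power lift, an isobaric automorphic representation of $\GL_5$ \cite{Kim}. The
series $L(s,\Pi\times\widetilde\Pi)$ has non-negative coefficients, and it is
polynomially bounded in $r$ by the Phragm\'en--Lindel\"of principle. Hence
$$
\prod_{p\nmid N}\bigl(1+|\lambda(p^4)|^2p^{-\sigma}\bigr)\ll(2+|r|)^{O(1)}.
$$
Since $|\lambda(p^4)|^2p^{-\sigma}\le25$, this gives
$\sum_{p\nmid N}|\lambda(p^4)|^2p^{-\sigma}\ll\log(2+|r|)$. By Cauchy--Schwarz,
$\sum_{p\nmid N}|\lambda(p^4)|p^{-\sigma}\ll\sqrt{\log(2+|r|)}$, and (1) follows.

For (2), recall the covariants of a binary quartic \cite{Ol}. The quartic, its
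Hessian and its two invariants have (degree, order) equal to $(1,4)$, $(2,4)$,
$(2,0)$ and $(3,0)$, and they are algebraically independent. The algebra of all
covariants is free over the ring that they generate, with basis $1$ and a
covariant of type $(3,6)$. In terms of representations of $\SL_2$, this says that
$$
\sum_{k\ge0}\Sym^k(\Sym^4)X^k=\frac1{(1-X^2)(1-X^3)}
\sum_{a,b\ge0}\sum_{d=0}^1\Sym^{4a+4b+6d}X^{a+2b+3d}.
$$
Taking traces at the Satake parameters gives (2).
\end{proof}

For an even, rapidly decaying function $h$ and $\sigma>1$, put
$$
\M(s,h)=2\sum_{j=1}^\infty\frac{L(s,\Sym^4f_j)}{L(1,\Sym^2f_j)}h(r_j)
+\frac1\pi\int_\R\frac{L_r(s)}{|\zeta(1+2ir)|^2}h(r)\,dr.
$$
This is holomorphic in $s$, by Lemma~\ref{lem:series}, Weyl's law and the bound
\begin{equation}\label{eqn:HL}
L(1,\Sym^2f_j)\gg_\varepsilon r_j^{-\varepsilon}
\end{equation}
of Hoffstein and Lockhart \cite{HL}.

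Let $\psi_p$ be the character of $\Q_p/\Z_p$ that agrees with $e(x)$ on
$\Z[1/p]$, so that $\prod_p\psi_p(x)=e(x)$ for $x\in\Q$. We give $\Z_p$ measure
$1$. For $x\in\Q_p^\times$ with $v_p(x)=k$, set
\begin{equation}\label{eqn:Kp}
K_{s,p}(x)=\begin{cases}
\nu_s(p^k)-p^{-1}\nu_s(p^{k+1})&\mbox{if }k\ge0,\\
\int_{\Z_p^\times}\psi_p\bigl(x(a+a^{-1})\bigr)\,da&\mbox{if }k<0.
\end{cases}
\end{equation}
This is even in $x$, and equals $1$ on $\Z_p^\times$. For $x\in\Q^\times$, put
$K_s(x)=\prod_pK_{s,p}(x)$.

\begin{proposition}\label{prop:tf}
Let $g\in C_c^\infty(\R)$ be even, with $\int_\R g(u)\,du=0$. Define
$$
h(r)=\frac1{\pi r\tanh(\pi r)}\int_\R g(u)e^{-2iru}\,du,\qquad
\varphi(x)=\frac1{\pi^2}\int_\R g(u)e\bigl(4x\sinh^2\tfrac u2\bigr)\,du.
$$
Then, for $\sigma>2$,
$$
\M(s,h)=\zeta(2s)\zeta(3s)\biggl[\frac{g(0)}{\pi^2}
+\sum_{x\in\Q^\times}K_s(x)e(2x)\varphi(x)\biggr].
$$
\end{proposition}
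\begin{proof}
The function $h$ is even, and it is holomorphic and rapidly decaying for
$|\Im(r)|\le\frac34$. Kuznetsov's formula \cite[Thm.~2.2]{Mo} therefore gives
$$
2\sum_j\frac{\lambda_j(n^2)h(r_j)}{L(1,\Sym^2f_j)}
+\frac1\pi\int_\R\frac{\tau_r(n^2)h(r)}{|\zeta(1+2ir)|^2}\,dr
=\frac{g(0)}{\pi^2}\delta_{n=1}
+\sum_{c=1}^\infty\frac{S(n^2,1;c)}{c}h^+\!\Bigl(\frac{4\pi n}c\Bigr),
$$
where $h^+(y)=\frac{2i}\pi\int_\R\frac{rh(r)}{\cosh(\pi r)}J_{2ir}(y)\,dr$. From
$$
J_{2ir}(y)-J_{-2ir}(y)=-\frac{2i}\pi\sinh(\pi r)\int_\R\cos(y\cosh u)e^{2iru}\,du
$$
we get
$$
h^+(4\pi x)=\frac2{\pi^2}\int_\R g(u)\cos(4\pi x\cosh u)\,du
=e(2x)\varphi(x)+e(-2x)\varphi(-x).
$$
Multiply by $\nu_s(n)$ and sum over $n$. We have $\varphi(x)\ll\min(|x|,1)$, so
by Weil's bound the sum over $c$ is $O(n^{1/2+\varepsilon})$ even with absolute
values. Thus the double sum converges absolutely for $\sigma>2$.

Now collect the terms with $n/c=x$. By twisted multiplicativity,
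$$
\sum_{n/c=x}\nu_s(n)\frac{S(n^2,1;c)}c
=\prod_p\sum_{l\ge\max(0,-v_p(x))}\nu_s\bigl(p^{l+v_p(x)}\bigr)
\frac{S(x^2p^{2l},1;p^l)}{p^l}.
$$
If $p\mid m$ then $S(m,1;p^l)$ equals $-1$ for $l=1$ and $0$ for $l\ge2$. If
$p\nmid y$ then $S(y^2,1;p^l)=S(y,y;p^l)$. Hence the factor at $p$ is
$K_{s,p}(x)$.
\end{proof}

\section{A reciprocity formula}\label{sec:rec}
Every $x\in\Q^\times$ can be written as $m^2/D$ with $m\in\Q^\times$ and $D$ a
squarefree integer. We will apply Poisson summation in $m$, over $\Q$.
Throughout this section, $1<\sigma\le3$.

We first recall some standard facts about Gauss sums \cite{We}. For
$c\in\Q_p^\times$, put
$$
G_p(c)=\lim_{j\to\infty}\int_{p^{-j}\Z_p}\psi_p(cm^2)\,dm=\gamma_p(c)|2c|_p^{-1/2}.
$$
The number $\gamma_p(c)$ has modulus $1$, depends only on the square class of
$c$, and satisfies $\gamma_p(-c)=\overline{\gamma_p(c)}$. For a unit $u$ we have
$$
\gamma_p(u)=1,\quad\gamma_p(pu)=\bigl(\tfrac up\bigr)\gamma_p(p)\quad(p>2),\qquad
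\gamma_2(u)=\frac{1+\psi_2(u/4)}{\sqrt2},\quad\gamma_2(2u)=\psi_2(u/8).
$$
In particular, $\gamma_p^4=1$ for $p>2$ and $\gamma_2^4=-1$. For $c\in\Q^\times$,
\begin{equation}\label{eqn:product}
\prod_p\gamma_p(c)=e\bigl(\tfrac18\sgn c\bigr).
\end{equation}
Let $\one_i$ be the characteristic function of $p^i\Z_p$. If
$v_p(4cp^{2i})\le0$ then
\begin{equation}\label{eqn:gauss}
\int_{p^i\Z_p}\psi_p(cm^2+my)\,dm
=G_p(c)\,\psi_p\Bigl(-\frac{y^2}{4c}\Bigr)\one_i\Bigl(\frac y{2c}\Bigr).
\end{equation}

For $D\in\Z_p$ with $\delta=v_p(D)\in\{0,1\}$, define
$$
\Phi_{D,p}(m)=|m|_p^{-s}K_{s,p}(m^2/D)\,\psi_p(2m^2/D),\qquad
\widehat\Phi_{D,p}(y)=\int_{\Q_p}\Phi_{D,p}(m)\psi_p(my)\,dm.
$$
Write $X=p^{-s}$. By \eqref{eqn:nu}, for $v_p(m)=i\ge\delta$ we have
\begin{equation}\label{eqn:nearzero}
\Phi_{D,p}(m)=A_\delta-X^{i+1-\delta}\,\frac{1-X/p}{1-X},\qquad
A_0=\frac{1-X^2/p}{1-X},\quad A_1=\frac{X-1/p}{1-X},
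\end{equation}
and we set $\Phi_{D,p}(0)=A_\delta$. We attach to $m$ and to the dual variable
$y$ the quantities
$$
x=\frac{m^2}D,\qquad m'=\frac{Dy}8,\qquad x'=-\frac{m'^2}D.
$$
In the proofs of the next three lemmas we drop the subscript $p$, and write
$\gamma=\gamma_p(D)$.

\begin{lemma}\label{lem:odd}
If $p$ is odd then
$\widehat\Phi_{D,p}(y)=\overline{\gamma_p(D)}\,|D|_p^{1/2}\,\Phi_{-D,p}(m')$.
\end{lemma}
\begin{proof}
For $j\ge0$, put
\begin{align*}
Q_D(m)&=\gamma|D|^{1/2}|m|^{-1-s}\psi(4m^2/D)\bigl(1-\one_0(m)\bigr),\\
R_{D,j}(m)&=\one_{j+\delta}(m)+\bar\gamma\,p^{-j-\delta/2}\one_{-j}(m),\\
C_D(m)&=\frac{\one_0(m)}p\sum_{u\bmod p}\Bigl(\frac{u(u-4)}p\Bigr)\psi(um^2/D)
\qquad(\mbox{if }\delta=1).
\end{align*}
We claim that
\begin{equation}\label{eqn:decomp}
\Phi_D=Q_D+\Bigl(1-\frac Xp\Bigr)\sum_{j=1}^\infty X^jR_{D,j}+
\begin{cases}
\frac12\bigl(1-\frac Xp\bigr)R_{D,0}&\mbox{if }\delta=0,\\
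C_D-\frac XpR_{D,0}&\mbox{if }\delta=1.
\end{cases}
\end{equation}
If $|m|>1$ then $v(x)\le-2$, and Sali\'e's evaluation of Kloosterman sums to
prime power moduli \cite[\S12.3]{IK} reads
$K_s(x)=\psi(2x)G(x)+\psi(-2x)G(-x)$. Hence
$\Phi_D(m)=Q_D(m)+\bar\gamma|D|^{1/2}|m|^{-1-s}$, in agreement with
\eqref{eqn:decomp}. If $v(m)\ge\delta$ then \eqref{eqn:decomp} follows from
\eqref{eqn:nearzero}, because $C_D=-1/p$ on $p\Z_p$. If $\delta=1$ and $v(m)=0$
then the terms with $R_{D,j}$ cancel. In that case $\Phi_D(m)=C_D(m)$, since
$a+\bar a+2\equiv u\pmod p$ has $1+\bigl(\frac{u(u-4)}p\bigr)$ solutions.

It remains to check the asserted identity for each of the three kinds of term.
Apply \eqref{eqn:gauss} with $c=4/D$ to each shell $|m|=p^j$, $j\ge1$. This gives
$$
\widehat Q_D(y)=\gamma^2G(4/D)\,Q_{-D}(m')=\gamma^3|D|^{1/2}Q_{-D}(m'),
$$
and $\gamma^3=\bar\gamma$. Next, $\widehat{\one}_i(y)=p^{-i}\one_{\delta-i}(m')$, so
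$$
\widehat R_{D,j}(y)=p^{-j-\delta}\one_{-j}(m')+\bar\gamma p^{-\delta/2}\one_{j+\delta}(m')
=\bar\gamma|D|^{1/2}R_{-D,j}(m').
$$
Finally, by \eqref{eqn:gauss} with $c=u/D$,
$$
\widehat C_D(y)=\gamma|D|^{1/2}\,\frac{\one_0(m')}p
\sum_{u\not\equiv0}\Bigl(\frac{u-4}p\Bigr)\psi\Bigl(-\frac{16m'^2}{uD}\Bigr).
$$
The substitution $u\mapsto16/u$ turns $\bigl(\frac{u-4}p\bigr)$ into
$\bigl(\frac{-1}p\bigr)\bigl(\frac{u(u-4)}p\bigr)$. Since
$\bigl(\frac{-1}p\bigr)\gamma=\bar\gamma$, we get
$\widehat C_D(y)=\bar\gamma|D|^{1/2}C_{-D}(m')$.
\end{proof}

At $p=2$ the same relation serves as a definition. Let $K_{s,2}^*$ be the
function on $\Q_2^\times$ given by
\begin{equation}\label{eqn:Kstar}
\widehat\Phi_{D,2}(y)=\overline{\gamma_2(D)}\,|D|_2^{1/2}\,
|m'|_2^{-s}K_{s,2}^*(x')\,\psi_2(2x').
\end{equation}
It is well defined, since nothing changes when $(D,y)$ is replaced by
$(t^2D,y/t)$ for a unit $t$, and it is holomorphic in $s$. Put
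$$
I^\pm(x)=\int_{\pm1+4\Z_2}\psi_2\bigl(x(a+a^{-1})\bigr)\,da.
$$

\begin{lemma}\label{lem:two}
Each of the functions $\K=K_{s,2}$ and $\K=K_{s,2}^*$ has the following
properties, uniformly in $s$.
\begin{enumerate}
\item For $v_2(x)\le-8$ we have $\K(x)=\kappa_+I^+(x)+\kappa_-I^-(x)$, with
$\kappa_\pm\ll1$ independent of $x$.
\item For $v_2(x)\ge-7$ we have $\K(x)\ll|x|_2^{\sigma/2}$, and $\K(xt)=\K(x)$
for $t\in1+2^7\Z_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $K_{s,2}$ this is clear from \eqref{eqn:nu} and \eqref{eqn:Kp}. To treat
$K_{s,2}^*$, we first show that
\begin{equation}\label{eqn:germ}
I^\pm(x)=\psi(\pm2x)G(\pm x)\qquad\mbox{for }v(x)\le-8.
\end{equation}
Since $I^-(x)=I^+(-x)$, it suffices to take the upper sign. The map
$a\mapsto a+a^{-1}$ is a similarity from each of the classes $5,13\bmod16$ onto
a class modulo $2^7$, so $5+8\Z_2$ contributes nothing. The map
$a\mapsto z=\sqrt a-1/\sqrt a$, with $\sqrt a\in1+4\Z_2$, is an isometry from
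$1+8\Z_2$ onto $8\Z_2$, and $a+a^{-1}=2+z^2$. Now \eqref{eqn:germ} follows from
\eqref{eqn:gauss}.

Write $\Phi_D=F_1+F_2+F_3+F_4$. Here $F_1$ and $F_2$ are the restrictions of
$\Phi_D$ to $v(x)\ge0$ and $-7\le v(x)\le-1$, while $F_3$ and $F_4$ are the
restrictions of $|m|^{-s}G(-x)$ and $|m|^{-s}\psi(4x)G(x)$ to $v(x)\le-8$.

By \eqref{eqn:nearzero}, $F_1$ is the sum of a multiple of $\one_\delta$ and
$(1-\frac X2)\sum_{i>\delta}X^{i-\delta}\one_i$. The condition $v(x')\le-8$
means that $v(y)<-\delta$, and in that range
\begin{equation}\label{eqn:F1}
\widehat F_1(y)=|D|^{-s}|y|^{-1-s}
=2^{5/2+3s}\,\bar\gamma|D|^{1/2}|m'|^{-s}G(-x').
\end{equation}

Next, note that $v(x)+v(x')=2v(my)-6$. Hence, if a function is supported on the
shell $v(x)=k$ and is invariant under multiplication of $m$ by $1+2^l\Z_2$, then
its Fourier transform is supported on $v(x')\ge-k-2l-6$. For $k<0$ we have
\begin{equation}\label{eqn:uint}
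K_s(x)\psi(2x)=\int_{\Z_2^\times}\psi(ux)\,da,\qquad u=\frac{(a+1)^2}a\in4\Z_2,
\end{equation}
so for $F_2$ we may take $l=\max(1,-k-3)$. For $F_3$ we may take $l=1$. It
follows that $\widehat F_2$ and $\widehat F_3$ are supported on $v(x')\ge-7$.

Lastly, we apply \eqref{eqn:gauss} to each shell of $F_4$. We find that
$\widehat F_4$ is supported on $v(x')\le-8$, where
\begin{equation}\label{eqn:F4}
\widehat F_4(y)=G(4/D)|m'|^{-s}\psi(4x')G(-x')
=-2^{3/2}\,\bar\gamma|D|^{1/2}|m'|^{-s}\psi(4x')G(x').
\end{equation}
Here we used $G(-x')=\gamma^2G(x')$ and $\gamma^4=-1$.

By \eqref{eqn:germ}, \eqref{eqn:F1} and \eqref{eqn:F4}, property (1) holds with
$\kappa_+=-2^{3/2}$ and $\kappa_-=2^{5/2+3s}$. The bound in (2) holds because
$\int|\Phi_D|\ll1$. For the invariance, note that $\widehat F_4$ vanishes when
$v(x')\ge-7$, that every element of $1+2^7\Z_2$ is a square $t^2$, and that
$F_1+F_2+F_3$ is invariant under $m\mapsto tm$.
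\end{proof}

\begin{lemma}\label{lem:zero}
With $X=2^{-s}$, we have
$$
\gamma_2(D)\widehat\Phi_{D,2}(0)=\frac1{1-X}\begin{cases}
\frac1{\sqrt2}\bigl[1-X^2+X^3+i\chi_4(D)(1-X^3)\bigr]&\mbox{if }\delta=0,\\
X^4-\frac12X^3&\mbox{if }\delta=1.
\end{cases}
$$
\end{lemma}
\begin{proof}
By \eqref{eqn:nearzero}, the range $v(x)\ge0$ contributes $1+\frac X2$ to
$\widehat\Phi_D(0)$ if $\delta=0$, and $-\frac14$ if $\delta=1$.

On a shell with $v(x)=k<0$, the variable $x$ is uniformly distributed over a
coset $x_0(1+8\Z_2)$. For $a\equiv1,5,3\pmod8$, the number $u$ in
\eqref{eqn:uint} is $4$, $20$, $48$, respectively, times an element of
$1+8\Z_2$. For $a\equiv7\pmod8$ we have $u=-z^2$ with $z\in8\Z_2$, as in the
proof of \eqref{eqn:germ}. Thus the mean value of \eqref{eqn:uint} on the shell is
$$
\tfrac18\bigl[\psi(4x_0)+\psi(20x_0)\bigr]\delta_{k\ge-5}
+\tfrac18\psi(48x_0)\delta_{k\ge-7}+\int_{8\Z_2}\psi(-x_0z^2)\,dz,
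$$
which takes the following values:
$$
\begin{array}{c|cccccccc}
k&-1&-2&-3&-4&-5&-6&-7&\le-8\\ \hline
\mbox{mean}&\frac12&\frac12&0&G(x_0)&0&G(-x_0)&-G(-x_0)&G(-x_0).
\end{array}
$$
The shell $|m|=2^j$ has $k=-2j-\delta$ and measure $2^{j-1}$, and on it
$|m|^{-s}=X^j$. For $\delta=0$ we therefore get
$$
\widehat\Phi_D(0)=1+X+\frac{\gamma X^2}{\sqrt2}+\frac{\bar\gamma X^3}{\sqrt2(1-X)},
\qquad\mbox{where }\gamma=\frac{1+i\chi_4(D)}{\sqrt2}.
$$
For $\delta=1$ we get
$\widehat\Phi_D(0)=\frac{\bar\gamma}2\bigl(-X^3+\frac{X^4}{1-X}\bigr)$.
Multiplying by $\gamma$ gives the lemma.
\end{proof}

For $x\in\Q^\times$, put $K_s^*(x)=K_{s,2}^*(x)\prod_{p>2}K_{s,p}(x)$.

\begin{proposition}\label{prop:rec}
Let $\varphi$ be a smooth function on $\R$ that vanishes near $0$ and satisfies
$x^k\varphi^{(k)}(x)\ll_k|x|^{-1/2}$ for all $k\ge0$. For $x>0$, define
$$
\widetilde\varphi_\pm(w)=\int_0^\infty\varphi(\pm t)t^{w-1}\,dt,\qquad
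\varphi^*(\mp x)=e(\mp\tfrac18)\,x^{s/2}\int_\R|t|^{-s}\varphi(\pm t^2)
e(8t\sqrt x)\,dt.
$$
Then, for $2<\sigma\le3$,
$$
\sum_{x\in\Q^\times}K_s(x)e(2x)\varphi(x)
=\mathcal{R}(s,\varphi)+\sum_{x\in\Q^\times}K_s^*(x)e(2x)\varphi^*(x),
$$
where both series converge absolutely and
$$
\mathcal{R}(s,\varphi)=\frac{\zeta(s)}{2\sqrt2\,\zeta(3s)}\sum_\pm
e(\mp\tfrac18)\,\widetilde\varphi_\pm\b\bigl(\tfrac{1-s}2\bigr)
\bigl[Z_1(s)\pm iZ_4(s)\bigr].
$$
\end{proposition}
\begin{proof}
We have $\varphi^*(x)\ll_A|x|^{\sigma/2}(1+|x|)^{-A}$. Absolute convergence then
follows as in Proposition~\ref{prop:tf}, using Lemma~\ref{lem:two} and
\eqref{eqn:germ} at the prime $2$.

For a squarefree integer $D$ of either sign, put $\Phi_D=\prod_p\Phi_{D,p}$ and
$F_D(m)=|m|^{-s}\varphi(m^2/D)$. By the product formula, the left-hand side is
$$
\frac12\sum_D\sum_{m\in\Q}\Phi_D(m)F_D(m).
$$
We claim that the inner sum equals
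$\sum_{y\in\Q}\widehat\Phi_D(y)\widehat F_D(y)$, where
$\widehat F_D(y)=\int_\R F_D(m)e(-my)\,dm$.

To justify this, let $\|\Phi\|$ denote the sum, over the cosets of $\Z_p$ (or of
$\widehat\Z$ in the finite ad\`eles), of the supremum of $|\Phi|$ on the coset.
Since $F_D(t)$ and $\widehat F_D(t)$ are $O((1+|t|)^{-2})$, both sides of the
claimed identity are continuous for the norm $\|\Phi\|+\|\widehat\Phi\|$. They
agree for locally constant, compactly supported $\Phi$, by the classical Poisson
formula. By \eqref{eqn:decomp} and the proof of Lemma~\ref{lem:two}, each
$\Phi_{D,p}$ is a limit of such functions in this norm. For $p\nmid2D$, the norm
of $\Phi_{D,p}-\one_0$ is $O(p^{-\sigma})$. Hence $\Phi_D$ is also such a limit,
and the claim follows.

Let $\pm=\sgn D$. For $y\ne0$, Lemma~\ref{lem:odd}, \eqref{eqn:Kstar} and
\eqref{eqn:product} give
$$
\widehat\Phi_D(y)=e(\mp\tfrac18)|D|^{-1/2}|m'|^sK_s^*(x')e(2x'),
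$$
while
$$
\widehat F_D(y)=|D|^{\frac{1-s}2}\int_\R|t|^{-s}\varphi(\pm t^2)
e\bigl(8t\sqrt{|x'|}\bigr)\,dt.
$$
Their product is $K_s^*(x')e(2x')\varphi^*(x')$. Each $x'\in\Q^\times$ arises
from exactly two pairs $(D,y)$, so these terms give the dual sum.

For $y=0$ we have
$\widehat F_D(0)=|D|^{\frac{1-s}2}\widetilde\varphi_\pm(\frac{1-s}2)$ and
$$
\widehat\Phi_D(0)=e(\mp\tfrac18)\,\gamma_2(D)\widehat\Phi_{D,2}(0)
\prod_{p\nmid2D}A_0\prod_{2<p\mid D}p^{-1/2}A_1.
$$
By Lemma~\ref{lem:zero}, the sum over $D$ of a given sign splits into two Euler
products, attached to $\chi=1$ and $\chi=\chi_4$. With $Y=\chi(p)p^{-s/2}$, the
factor at an odd prime is
$$
A_0+YA_1=\frac{(1+Y^3)(1-Y/p)}{1-Y^2},
$$
which is the Euler factor of
$\zeta(s)L(\frac{3s}2,\chi)/\bigl(\zeta(3s)L(1+\frac s2,\chi)\bigr)$. With
$Y=2^{-s/2}$, the factor at $2$ for $\chi=1$ is
$$
\frac{1-Y^4+Y^6-Y^7+2Y^9}{\sqrt2(1-Y^2)}
=\frac{(1+Y^3)(1-Y^3-Y^4+2Y^6)}{\sqrt2(1-Y^2)},
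$$
and for $\chi=\chi_4$ it is $\pm i(1-Y^6)/\bigl(\sqrt2(1-Y^2)\bigr)$. These
combine to give $\mathcal{R}(s,\varphi)$.
\end{proof}

\section{Choice of the test function}\label{sec:spec}
At the central point, Weil's bound for the dual sum would give an error as large
as the main term. We therefore return to the spectrum.

\begin{lemma}\label{lem:kloosterman}
Let $\K_s$ be $K_s$ or $K_s^*$. Let $V$ be a smooth function supported in
$1\le|x|\le2$, with $|V^{(k)}|\le1$ for $0\le k\le4$. For $\Delta>0$ and
$\tau\in\R$, the series
$$
\mathcal{S}(s)=\sum_{x\in\Q^\times}\K_s(x)|x|^{i\tau}V(x/\Delta)
$$
continues holomorphically from $\sigma>2$ to $\sigma>1$. For
$1+\varepsilon\le\sigma\le3$ it satisfies
$$
\mathcal{S}(s)\ll_\varepsilon\begin{cases}
\Delta^{-\varepsilon}(1+|\tau|)^{1/2+\varepsilon}&\mbox{if }\Delta\le2,\\
\Delta^4&\mbox{if }\Delta\ge1\mbox{ and }\tau=0.
\end{cases}
$$
\end{lemma}
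\begin{proof}
The conclusions of Lemma~\ref{lem:two} are unchanged under $x\mapsto-x$, so we
may assume that $\eta(x)=|x|^{i\tau}V(x/\Delta)$ is supported on $x>0$. If
$v_2(x)=k$ then, as in Proposition~\ref{prop:tf},
$$
\prod_{p>2}K_{s,p}(x)=\sum_{\substack{n,c\text{ odd}\\2^kn/c=x}}
\nu_s(n)\frac{S(4^kn^2,1;c)}c.
$$
For $k\ge-7$, we expand the factor at $2$ in Dirichlet characters $\chi$ modulo
$2^7$. These terms become a combination, with coefficients
$O(2^{-k\sigma/2}|\nu_s(n)|)$, of the sums
\begin{equation}\label{eqn:cusp0}
\sum_{c\text{ odd}}\bar\chi(c)\frac{S(\overline Nm,1;c)}{c\sqrt N}\,
\eta\Bigl(\frac{\sqrt m}{c\sqrt N}\Bigr),\qquad N=2^{14},\quad m=4^{k+7}n^2.
\end{equation}
For $k\le-8$, we write $I^\pm$ in terms of $I^++I^-$ and $I^+-I^-$ and
substitute $a\mapsto na$. These terms together become a combination, with
coefficients $O(|\nu_s(n)|)$, of the sums
\begin{equation}\label{eqn:cuspinf}
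\sum_{2^8\mid c}\frac1c\,\eta\Bigl(\frac nc\Bigr)
\sum_{a\in(\Z/c\Z)^\times}\chi(a)e\Bigl(\frac{n^2a+\bar a}c\Bigr),
\qquad\chi\in\{1,\chi_4\}.
\end{equation}
All of the coefficients are holomorphic in $s$.

Now \eqref{eqn:cusp0} and \eqref{eqn:cuspinf} are sums of Kloosterman sums with
character $\chi$ for $\Gamma_0(2^{14})$ and $\Gamma_0(2^8)$, at the pairs of
cusps $(\infty,\mathfrak b)$ with $\mathfrak b=0$ and $\mathfrak b=\infty$,
respectively. In the second case put $m=n^2$. The Kuznetsov formula with
nebentypus \cite[\S4.1]{Dr} expresses each of them as
\begin{equation}\label{eqn:spectral}
\int\overline{\rho_{\varpi,\infty}(m)}\,\rho_{\varpi,\mathfrak b}(1)\,
\widehat\eta(\varpi)\,d\varpi,\qquad
\widehat\eta(\varpi)=\int_0^\infty\mathcal{J}_\varpi(4\pi x)\eta(x)\,\frac{dx}x.
\end{equation}
Here $\varpi$ runs over orthonormal bases of Maass cusp forms and Eisenstein
series of weight $0$ (for even $\chi$) or $1$ (for odd $\chi$), and of
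holomorphic cusp forms of weights $\ell\ge2$. The $\rho$ are normalized Fourier
coefficients. Up to bounded constants, $\mathcal{J}_\varpi$ is
$$
\frac{J_{2ir}-J_{-2ir}}{\sinh(\pi r)},\qquad
\frac{J_{2ir}+J_{-2ir}}{\cosh(\pi r)},\qquad J_{\ell-1}
$$
in the three cases.

Every spectral parameter $r$ that occurs is real. In weight $1$ this is
automatic \cite[\S4]{DFI}. In weight $0$ the forms are invariant under
$\Gamma_0(2^{14})\cap\Gamma_1(2^7)$, which is conjugate to $\Gamma(128)$. By
\cite[Thm.~1.1]{BLS}, the Selberg eigenvalue conjecture holds for $\Gamma(M)$
whenever $M\le226$.

Put $R_\varpi=1+|r|$ or $R_\varpi=\ell$, as appropriate. Since the level is
fixed, we have the following standard estimates. The set of $\varpi$ with
$R\le R_\varpi\le R+1$ has measure $O(R)$. The Eisenstein coefficients are
$O((mR_\varpi)^\varepsilon)$. The cusp forms may be chosen to be eigenfunctions
of the Hecke operators of odd index. Then newform theory, the Kim--Sarnak bound
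and \cite{HL} give, for odd $n$,
$$
\rho_{\varpi,\infty}(2^an^2)\ll2^{a/8}|\lambda_\varpi(n^2)|R_\varpi^\varepsilon,
\qquad\rho_{\varpi,\mathfrak b}(1)\ll R_\varpi^\varepsilon.
$$
We sum \eqref{eqn:spectral} over $n$ using Lemma~\ref{lem:series}(1), or
Deligne's bound for the holomorphic forms. The sum over $k$ converges because
$\frac\sigma2>\frac14$. Hence the spectral expansion of $\mathcal{S}(s)$ is
dominated, uniformly for $1+\varepsilon\le\sigma\le3$, by a multiple of
\begin{equation}\label{eqn:majorant}
\int R_\varpi^\varepsilon\,|\widehat\eta(\varpi)|\,d\varpi.
\end{equation}

Suppose that $\Delta\le2$. By the power series of the Bessel function,
$J_{2ir}(4\pi x)$ equals $(2\pi x)^{2ir}/\Gamma(1+2ir)$ times a function whose
derivatives are bounded on $[0,4]$, uniformly in $r$. Integrating by parts, we get
$$
\widehat\eta(\varpi)\ll\frac{\log(4/\Delta)}{(1+|r|)^{1/2}}
\sum_\pm(1+|\tau\pm2r|)^{-4},
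$$
where the logarithm is needed only near $r=0$. For holomorphic forms,
$\widehat\eta(\varpi)\ll(8\pi)^\ell/\Gamma(\ell)$. Inserting these bounds in
\eqref{eqn:majorant} gives the first estimate.

Suppose that $\Delta\ge1$. The function $\mathcal{J}_\varpi(4\pi x)$ is
uniformly bounded for $x\ge1$. It is an eigenfunction of
$(x\frac d{dx})^2+(4\pi x)^2$, with eigenvalue $-4r^2$ or $(\ell-1)^2$. Moving
the square of this operator onto $\eta$ gives
$\widehat\eta(\varpi)\ll(\Delta+|\tau|)^4R_\varpi^{-4}$, which yields the second
estimate. In both cases \eqref{eqn:majorant} is finite, and this gives the
continuation.
\end{proof}

In the next proposition we regard $W$ as an even function on $\R$ when it
appears in $\M(s,W)$.

\begin{proposition}\label{prop:edge}
Let $T^{1/2}\le H\le T$ and $U=T/H$. Let $W$ be smooth and supported in
$[T,T+H]$, with $W^{(k)}\ll_{k,\varepsilon}T^\varepsilon H^{-k}$. Fix
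$\sigma\in(1,\frac32]$ and suppose that $|\Im(s)|\le\log T$. Then
$$
\M(s,W)=\frac{2\zeta(2s)}{\pi^2}\int_0^\infty
W(r)\bigl[\zeta(3s)r+B(s)r^{1-s}\bigr]\,dr
+O_{\sigma,\varepsilon}\bigl(T^\varepsilon U^{3/2}\bigr).
$$
\end{proposition}
\begin{proof}
Fix an even $\omega\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$. We apply
Proposition~\ref{prop:tf} with
$$
g(u)=-\frac14\frac{d^2}{du^2}\bigl[\omega(T^{1/3}u)g_1(u)\bigr],\qquad
g_1(u)=\int_\R\frac{\tanh(\pi r)}rW(|r|)e^{2iru}\,dr.
$$
Since $H\ge T^{1/2}$, every Schwartz seminorm of $(1-\omega(T^{1/3}u))g_1(u)$ is
negligible. Hence $h(r)=W(|r|)+O_A(T^{-A}(1+|r|)^{-A})$ on $\R$, so
$\M(s,h)-\M(s,W)$ is negligible. Likewise, $g(0)=2\int_0^\infty rW(r)\,dr$ up to
a negligible error, and this gives the term with $\zeta(3s)$.

Next we record some properties of $\varphi$. The substitution
$\xi=2\sinh\frac u2$ gives
$$
\varphi(x)=\int_\R q(\xi)e(x\xi^2)\,d\xi,\qquad
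q(\xi)=\frac{g(u)}{\pi^2\cosh\frac u2}.
$$
Integration by parts in $r$ shows that
\begin{equation}\label{eqn:qbound}
\Bigl(\xi\frac d{d\xi}\Bigr)^kq(\xi)\ll_{k,A}T^{1+\varepsilon}HU^k(1+H|\xi|)^{-A}.
\end{equation}
The operator $x\frac d{dx}$ on $\varphi$ corresponds to
$-\frac12(1+\xi\frac d{d\xi})$ on $q$. Thus
\begin{equation}\label{eqn:phibound}
x^k\varphi^{(k)}(x)\ll_kT^{1+\varepsilon}U^k,
\end{equation}
and the left-hand side is also $O_{k,T}(|x|^{-1/2})$ by stationary phase.
Moreover, $\varphi(0)=0$, and $\varphi$ and all its derivatives are negligible
for $|x|\le T^{5/4}$. Indeed, in that range the $k$th derivative of
$\omega(T^{1/3}u)e(4x\sinh^2\frac u2)$ with respect to $u$ is $O(T^{11k/12})$,
and we may integrate by parts against $e^{2iru}$, where $|r|\ge T$.

Write $\varphi=\omega\varphi+\varphi_1$. Propositions~\ref{prop:tf} and
\ref{prop:rec} give, for $2<\sigma<3$,
\begin{equation}\label{eqn:master}
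\frac{\M(s,h)}{\zeta(2s)\zeta(3s)}=\frac{g(0)}{\pi^2}+\mathcal{R}(s,\varphi_1)
+\sum_xK_s(x)e(2x)(\omega\varphi)(x)+\sum_xK_s^*(x)e(2x)\varphi_1^*(x).
\end{equation}
Split both sums using a smooth partition of unity $\sum_\Delta V_0(x/\Delta)=1$,
where $\Delta$ runs over the powers of $\sqrt2$ and $V_0$ is supported in
$1\le|x|\le2$. By Mellin inversion, for $x>0$,
\begin{equation}\label{eqn:dualmellin}
\varphi_1^*(\mp x)=\frac{e(\mp\frac18)}{2\pi i}\int
\widetilde\varphi_{1,\pm}(w)\frac{\Gamma_\R(1-s-2w)}{\Gamma_\R(s+2w)}
\,8^{s+2w-1}x^{s+w-\frac12}\,dw,
\end{equation}
along any vertical line on which $0<\Re(s+2w)<1$. Taking $\Re(s+2w)=\frac12$, we
see that $(x\frac d{dx})^k\varphi_1^*(x)$ is $O(|x|^{1/4})$ as $x\to0$. It also
decays rapidly at infinity, and both statements hold locally uniformly for
$1<\sigma<3$. Therefore Lemma~\ref{lem:kloosterman} continues
\eqref{eqn:master}, piece by piece, to $\sigma>1$. From now on, $s$ is as in the
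statement.

The sum involving $\omega\varphi$ is negligible by Lemma~\ref{lem:kloosterman},
because $(x\frac d{dx})^k(\omega\varphi)\ll T^{-A}|x|$. For the same reason,
\begin{equation}\label{eqn:cutoff}
\widetilde\varphi_{1,\pm}(w)=\widetilde\varphi_\pm(w)+O_A\bigl(T^{-A}(1+|w|)^{-A}\bigr)
\qquad\mbox{for }-\tfrac12\le\Re(w)<0.
\end{equation}
Since $\int q=0$, we may replace $e(x\xi^2)$ by $e(x\xi^2)-1$ in the integral
for $\varphi$. In the same strip we thus obtain
\begin{equation}\label{eqn:phimellin}
\widetilde\varphi_\pm(w)=(2\pi)^{-w}\Gamma(w)e^{\pm\pi iw/2}\,\mathcal{I}(w),\qquad
\mathcal{I}(w)=\int_\R q(\xi)|\xi|^{-2w}\,d\xi.
\end{equation}

Consider next the pieces of the dual sum with $\Delta\ge1$. By
\eqref{eqn:phibound}, the $k$th derivative of $|t|^{-s}\varphi_1(\pm t^2)$ is
$O(T^{1+\varepsilon}(U/|t|)^k)$, and it is negligible for $|t|\le T^{5/8}$. As
$U\le T^{1/2}$, repeated integration by parts shows that $\varphi_1^*$ and all
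its derivatives are $O_A((T|x|)^{-A})$ for $|x|\ge1$. By
Lemma~\ref{lem:kloosterman}, these pieces are negligible.

For the pieces with $\Delta<1$, we use \eqref{eqn:dualmellin} with
$w=-\frac12+i\tau$. The factor of $\mathcal{I}(w)$ in \eqref{eqn:phimellin} is
$O((1+|\tau|)^{-1})$, and the quotient of gamma functions is
$O(T^\varepsilon(1+|\tau|)^{1/2})$. The power of $x$ has real part $\sigma-1>0$,
so the sum over $\Delta$ converges. By Lemma~\ref{lem:kloosterman}, the total
contribution is
$$
\ll1+T^\varepsilon\int_\R(1+|\tau|)^\varepsilon
\bigl|\mathcal{I}(-\tfrac12+i\tau)\bigr|\,d\tau.
$$
By Plancherel's theorem and \eqref{eqn:qbound},
$$
\int_\R\Bigl(1+\frac{\tau^2}{U^2}\Bigr)\bigl|\mathcal{I}(-\tfrac12+i\tau)\bigr|^2\,d\tau
\ll\int_0^\infty\Bigl(|q(\xi)|^2+\frac{|\xi q'(\xi)|^2}{U^2}\Bigr)\xi^3\,d\xi
\ll T^\varepsilon U^2.
$$
Hence, by Cauchy--Schwarz, the dual sum is $O(T^\varepsilon U^{3/2})$.

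It remains to evaluate $\mathcal{R}(s,\varphi_1)$. Put $w=\frac{1-s}2$. We have
$\mathcal{I}(w)=\pi^{-2}\int_\R g(u)|2\sinh\frac u2|^{-2w}\,du$. Replacing
$2\sinh\frac u2$ by $u$ changes this by
$O(T^{1+\varepsilon}H^{-2})=O(T^\varepsilon)$. As a distribution on $r\ne0$,
$$
\int_\R|u|^{-2w}e^{2iru}\,du=2\Gamma(1-2w)\sin(\pi w)|2r|^{2w-1}.
$$
So \eqref{eqn:cutoff}, \eqref{eqn:phimellin} and the reflection and duplication
formulas give
$$
\widetilde\varphi_{1,\pm}(w)=\frac2{\pi^{3/2}}(2\pi)^{-w}e^{\pm\pi iw/2}\,
\Gamma(\tfrac12-w)\int_0^\infty W(r)r^{2w}\,dr+O(T^\varepsilon).
$$
Since $e(\mp\frac18)e^{\pm\pi iw/2}=e^{\mp\pi is/4}$, we conclude that
$$
\zeta(3s)\mathcal{R}(s,\varphi_1)
=\frac2{\pi^2}B(s)\int_0^\infty W(r)r^{1-s}\,dr+O(T^\varepsilon).
$$
\end{proof}

\begin{remark}
The two poles of $B$ in $\sigma>0$ provide independent checks on the constants,
including the Euler factor at $2$. First, $B$ has residue $\pi$ at $s=1$, so the
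main term has residue $\frac2\pi\zeta(2)\int W(r)\,dr$ there. This agrees with
the residue $\frac2\pi\int W(r)|\zeta(1+4ir)|^2\,dr$ of the continuous spectrum,
because $|\zeta(1+it)|^2$ has mean value $\zeta(2)$. Second, the pole of
$\zeta(2s)B(s)r^{-s}$ at $s=\frac23$ exactly cancels that of
$$
\frac{\zeta(s)}{\zeta(1-s)}\Bigl(\frac{2r^2}{\pi^2}\Bigr)^{1-2s}\zeta(2-2s)\zeta(3-3s),
$$
which is the image of the diagonal term under the functional equation.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:main1}}
Fix a small $\varepsilon>0$, and put
$$
\Omega(z,r)=(1-4z^2)(1-36z^2)e^{z^2}\,
\frac{L_\infty(\frac12+z,r)}{L_\infty(\frac12,r)}.
$$
The functional equation gives
\begin{equation}\label{eqn:afe}
L(\tfrac12,\Sym^4f_j)=\frac1{\pi i}\int_{\Re(z)=\frac12+\varepsilon}
L(\tfrac12+z,\Sym^4f_j)\,\Omega(z,r_j)\,\frac{dz}z.
\end{equation}
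For $r\asymp T$, the same formula holds for $L_r$ with a negligible error.
Indeed, the poles of the completed function at $z=\pm\frac12$ are cancelled by
zeros of $\Omega$, and all other poles have $|\Im(z)|\ge2r$. By the fourth
moment bound for the zeta-function,
$$
\int_T^{2T}\frac{|L_r(\frac12)|}{|\zeta(1+2ir)|^2}\,dr\ll T^{1+\varepsilon}.
$$
Hence, writing $W_z(r)=W(r)\Omega(z,r)$, we have
$$
\sum_{j=1}^\infty\frac{L(\frac12,\Sym^4f_j)}{L(1,\Sym^2f_j)}W(r_j)
=\frac1{2\pi i}\int_{\Re(z)=\frac12+\varepsilon}\M(\tfrac12+z,W_z)\,\frac{dz}z
+O(T^{1+\varepsilon}).
$$

By Stirling's formula, $\Omega(z,r)\ll r^{2\Re(z)}e^{-|z|^2/2}$ for
$-\frac12+\varepsilon\le\Re(z)\le1$. In particular, the range
$|\Im(z)|>\log T$ is negligible. In the remaining range, Stirling's formula
also shows that $T^{-1-2\varepsilon}W_z$ satisfies the hypotheses of
Proposition~\ref{prop:edge}. With an error of $O(T^{1+3\varepsilon}U^{3/2})$,
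the sum is therefore
$$
\frac2{\pi^2}\int W(r)r\cdot\frac1{2\pi i}\int_{\Re(z)=\frac12+\varepsilon}
\zeta(1+2z)\bigl[\zeta(\tfrac32+3z)+B(\tfrac12+z)r^{-\frac12-z}\bigr]
\Omega(z,r)\,\frac{dz}z\,dr.
$$

Move the inner contour to $\Re(z)=-\frac12+\varepsilon$, where the whole
expression is $O(HT^{2\varepsilon})$. The poles at $z=\frac12$ and
$z=\pm\frac16$ are cancelled by zeros of $\Omega$, so we pass only the double
pole at $z=0$. There $\Omega(0,r)=1$ and
$$
\frac{\partial\Omega}{\partial z}(0,r)
=\frac{\Gamma_\R'}{\Gamma_\R}(\tfrac12)+\log\frac{2r^2}{\pi^2}+O(r^{-1}).
$$
Thus the residue is
$\frac12\bigl[P_1(\log r)+r^{-1/2}P_2(\log r)\bigr]+O(r^{-1})$, and the
asymptotic formula follows.

Finally, we check the sign of $B(\frac12)$. For real $s>0$ with $s\ne1$, we have
$\frac1{s-1}<\zeta(s)<\frac s{s-1}$. Hence $\zeta(\frac12)<0$,
$\zeta(\frac34)<-3$ and $0<\zeta(\frac54)<5$. The first factor in the definition
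of $Z_1(\frac12)$ equals $1.05\ldots$, so $\cos(\frac\pi8)Z_1(\frac12)<-0.55$. On
the other hand, $0<L(\frac34,\chi_4)<1$ and $L(\frac54,\chi_4)>1-3^{-5/4}$, so
$\sin(\frac\pi8)Z_4(\frac12)<0.53$. The sum of these two terms is negative, and
therefore $B(\frac12)>0$.
\qed

\subsection{Proof of Theorem~\ref{thm:main2}}
By \eqref{eqn:afe}, Lemma~\ref{lem:series} and \eqref{eqn:HL}, for every
$\varepsilon'>0$,
\begin{equation}\label{eqn:convexity}
\frac{L(\frac12,\Sym^4f_j)}{L(1,\Sym^2f_j)}\ll_{\varepsilon'}r_j^{1+\varepsilon'}.
\end{equation}
Apply Theorem~\ref{thm:main1} with $W(r)=W_0(\frac{r-T}H)$, where $W_0$ is a
fixed non-zero smooth function from $\R$ to $[0,1]$ supported in $[0,1]$. The
main term is $\gg TH\log T$. Since $H\ge T^{3/5+\varepsilon}$, the error term is
$O(TH)$. The central values are real and $L(1,\Sym^2f_j)>0$, so the terms with
$L(\frac12,\Sym^4f_j)>0$ have sum $\gg TH\log T$. By \eqref{eqn:convexity}, the
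number of such terms is at least $HT^{-\varepsilon}$ when $T$ is large.
\qed

\subsection{Proof of Theorem~\ref{thm:main3}}
The series converges absolutely for $\Re(w)>3$, by \eqref{eqn:convexity} and
Weyl's law. Insert the partition of unity $\sum_TV_0(r/T)=1$, where $T$ runs
over the powers of $\sqrt2$. The terms with $T<2$ give an entire function. For
each $T\ge2$, apply Theorem~\ref{thm:main1} with $H=T$ and
$W(r)=V_0(r/T)(r/T)^{-w}$.

The resulting error terms are entire in $w$ and are
$O(T^{1+\varepsilon-\Re(w)})$, locally uniformly. Their sum is therefore
holomorphic for $\Re(w)>1$. The sum of the main terms differs by an entire
function from
$$
\frac1{\pi^2}\int_1^\infty\bigl[rP_1(\log r)+\sqrt r\,P_2(\log r)\bigr]r^{-w}\,dr.
$$
This is a rational function of $w$. Since $P_1$ and $P_2$ both have degree $1$,
its only poles are double poles at $w=2$ and $w=\frac32$.
\qed

\begin{thebibliography}{CFKRS05}

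\bibitem[BF26]{BF}
O.~Balkanova and D.~Frolenkov, \emph{Moments and non-vanishing of Maass form
symmetric square $L$-functions in short intervals}, arXiv:2609.11119.

\bibitem[BL17]{BL}
A.~R. Booker and M.~Lee, \emph{The Selberg trace formula as a Dirichlet series},
Forum Math. \textbf{29} (2017).

\bibitem[BLM19]{BLM}
V.~Blomer, X.~Li and S.~D. Miller, \emph{A spectral reciprocity formula and
non-vanishing for $L$-functions on $\GL(4)\times\GL(2)$}, J. Number Theory
\textbf{205} (2019), 1--43.

\bibitem[BLS20]{BLS}
A.~R. Booker, M.~Lee and A.~Str\"ombergsson, \emph{Twist-minimal trace formulas
and the Selberg eigenvalue conjecture}, J. Lond. Math. Soc. (2) \textbf{102}
(2020), 1067--1134.

\bibitem[CFKRS05]{CFKRS}
J.~B. Conrey, D.~W. Farmer, J.~P. Keating, M.~O. Rubinstein and N.~C. Snaith,
\emph{Integral moments of $L$-functions}, Proc. London Math. Soc. (3)
\textbf{91} (2005), 33--104.

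\bibitem[CI00]{CI}
J.~B. Conrey and H.~Iwaniec, \emph{The cubic moment of central values of
automorphic $L$-functions}, Ann. of Math. (2) \textbf{151} (2000), 1175--1216.

\bibitem[CM04]{CM}
J.~Cogdell and P.~Michel, \emph{On the complex moments of symmetric power
$L$-functions at $s=1$}, Int. Math. Res. Not. (2004), no.~31, 1561--1617.

\bibitem[DFI02]{DFI}
W.~Duke, J.~B. Friedlander and H.~Iwaniec, \emph{The subconvexity problem for
Artin $L$-functions}, Invent. Math. \textbf{149} (2002), 489--577.

\bibitem[Dra17]{Dr}
S.~Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the
error term in the dispersion method}, Proc. Lond. Math. Soc. (3) \textbf{114}
(2017), 684--732.

\bibitem[DW21]{DW}
A.~Diaconu and I.~Whitehead, \emph{On the third moment of $L(\frac12,\chi_d)$
II: the number field case}, J. Eur. Math. Soc. \textbf{23} (2021), 2051--2070.

\bibitem[HJL23]{HJL}
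J.~Hoffstein, J.~Jung and M.~Lee, \emph{Non-vanishing of symmetric cube
$L$-functions}, J. Lond. Math. Soc. (2) \textbf{107} (2023), 153--188.

\bibitem[HL94]{HL}
J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel
zero}, with an appendix by D.~Goldfeld, J.~Hoffstein and D.~Lieman, Ann. of
Math. (2) \textbf{140} (1994), 161--181.

\bibitem[IK04]{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc.
Colloq. Publ. 53, 2004.

\bibitem[ILS00]{ILS}
H.~Iwaniec, W.~Luo and P.~Sarnak, \emph{Low lying zeros of families of
$L$-functions}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{91} (2000),
55--131.

\bibitem[Kim03]{Kim}
H.~H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the
symmetric fourth of $\GL_2$}, with Appendix 1 by D.~Ramakrishnan and Appendix 2
by H.~H. Kim and P.~Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

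\bibitem[KS02]{KS}
H.~H. Kim and F.~Shahidi, \emph{Cuspidality of symmetric powers with
applications}, Duke Math. J. \textbf{112} (2002), 177--197.

\bibitem[Mot97]{Mo}
Y.~Motohashi, \emph{Spectral theory of the Riemann zeta-function}, Cambridge
Tracts in Math. 127, 1997.

\bibitem[Olv99]{Ol}
P.~J. Olver, \emph{Classical invariant theory}, London Math. Soc. Student Texts
44, 1999.

\bibitem[PPS89]{PPS}
S.~J. Patterson and I.~I. Piatetski-Shapiro, \emph{The symmetric-square
$L$-function attached to a cuspidal automorphic representation of $\GL_3$},
Math. Ann. \textbf{283} (1989), 551--572.

\bibitem[Sar01]{Sa}
P.~Sarnak, \emph{Comments on Robert Langlands' lecture ``Endoscopy and
beyond''}, letter, 2001.

\bibitem[Wei64]{We}
A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math.
\textbf{111} (1964), 143--211.

\bibitem[Zag77]{Za}
D.~Zagier, \emph{Modular forms whose Fourier coefficients involve
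zeta-functions of quadratic fields}, in Modular functions of one variable VI,
Lecture Notes in Math. 627, 1977, 105--169.

\end{thebibliography}
\end{document}
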